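\documentclass[prb,eqsecnum,preprint]{revtex4}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newenvironment{proof}{\par\noindent\textit{Proof.}\ }{\hfill$\square$\par\medskip}

\begin{document}
\title{Proof of condensation in an off-lattice restricted primitive model with cubic ions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The continuum restricted primitive model is considered with parallel hard cubes in place of hard spheres. The ions interact through the bare Coulomb potential and through nothing else. It is proved that a first order transition takes place at every sufficiently low temperature. The density jumps from nearly zero to nearly close packing at the chemical potential $-M/2+3T\ln(M/6T)+o(T)$, where $M$ is the Madelung constant of rock salt. This seems to be the first proof of a phase transition for hard ions in continuous space. Spherical ions and critical exponents are not covered.
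\end{abstract}
\maketitle

\section{Introduction}

In the restricted primitive model (RPM), identical hard ions carry point charges $q_i=\pm1$ at their centers $x_i\in\mathbb R^3$. In reduced units the energy is
\begin{equation}\label{H}
H=\sum_{i<j}\frac{q_iq_j}{|x_i-x_j|}
\end{equation}
when the cores are disjoint, and $+\infty$ otherwise. The cores are usually spheres. Here they are parallel unit cubes, so that the exclusion reads $|x_i-x_j|_\infty\ge1$. There is no lattice, no cutoff, no smearing of the charges and no added attraction.

With $\beta=1/T$ and $\Lambda=[0,L)^3$, the grand partition function and the pressure $p$ are
\begin{equation}
\Xi_\Lambda=\sum_{N\ge0}\frac{e^{\beta\mu N}}{N!}\sum_{q_1,\dots,q_N}\int_{\Lambda^N}e^{-\beta H}dx_1\cdots dx_N ,
\qquad \beta p=\lim_{L\to\infty}L^{-3}\ln\Xi_\Lambda .
\end{equation}
The number density is $\rho=\partial p/\partial\mu$, and close packing corresponds to $\rho=1$.

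Monte Carlo studies locate the critical point of the spherical RPM and place it in the Ising class \cite{Caillol}. They rest on the premise that Coulomb forces make hard ions condense. As ref.~\cite{Caillol} points out, this is not evident, since the potential repels as much as it attracts. The purpose of this paper is to prove condensation for cubic ions.

\begin{theorem}\label{main}
There is $T_0>0$ such that, for every $T<T_0$, the density is discontinuous at a chemical potential $\mu_{\rm cx}(T)$. As $T\to0$, its left and right limits satisfy $\rho_-\to0$ and $\rho_+\to1$, and
\begin{equation}\label{mucx}
\mu_{\rm cx}(T)=-\frac M2+3T\ln\frac{M}{6T}+o(T),\qquad M=1.74756\ldots
\end{equation}
\end{theorem}

The theorem concerns the low temperature part of the coexistence curve, where the dense phase is locally crystalline. It does not sharpen the numerical critical parameters of spherical ions, and it does not prove Ising universality. The advance is that a transition of hard ions in the continuum is established, and located, without numerical input or scaling hypothesis.

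\section{A brief historical survey}

A critical point of the RPM was obtained from approximate theories by Stell, Wu and Larsen in 1976 \cite{SWL}. The finite size scaling study of Caillol, Levesque and Weis gave $T_c=0.04917(2)$ and $\rho_c=0.080(5)$ \cite{CLW,Caillol}. Luijten, Fisher and Panagiotopoulos resolved Ising exponents for a finely discretized version \cite{LFP}. Kim and Fisher extrapolated such data to the continuum and found $T_c=0.04933(5)$ and $\rho_c=0.075(1)$ \cite{KF}. Later theoretical work still takes the existence of the transition from the simulations \cite{AD}.

Rigorous results begin with Onsager's lower bound on the energy \cite{Onsager}. They include the thermodynamic limit \cite{Griffiths,LL} and Debye screening at weak coupling \cite{BF}. The closest predecessor of Theorem~\ref{main} is the proof by Fr\"ohlich, Israel, Lieb and Simon of phase transitions in the \emph{lattice} Coulomb gas \cite{FILS}. It relies on reflection positivity, which is not available for hard cores in the continuum. Ionic crystals at zero temperature are the subject of refs.~\cite{BFK,Square}.

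In continuous space, first order transitions have been proved for the Widom-Rowlinson model \cite{Ruelle}, for models of Kac type \cite{LMP,HJLP}, for saturated interactions \cite{DRC} and for specially constructed radial potentials \cite{OpenAI}. The interactions in these works are integrable. I know of no earlier proof for an off-lattice system with the energy (\ref{H}). Three obstacles have to be overcome.

\begin{itemize}
\item[(i)] The Coulomb potential couples distant regions, and the expansions which prove screening require weak coupling. I use instead a variational screening inequality (Lemma~\ref{screen}). Its proof is a maximum principle, a tool used in other forms for the one-component plasma \cite{Thoma}.
\item[(ii)] The dense phase is not harmonic. It cannot be compressed, and opening a gap costs an energy linear in the gap. Two pieces of crystal which are out of register will be joined through a wall of thickness of order $1/T$, whose thermal expansion absorbs the misfit (Lemma~\ref{match}).
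\item[(iii)] No convergent expansion is known for either phase. The distinction between small and large contours is borrowed from Pirogov-Sinai theory \cite{Zahradnik,FV}, but its expansions are replaced by a convexity argument (Sec.~\ref{jump}).
\end{itemize}

\section{Analysis of the partition function}

The letters $C,c$ denote positive absolute constants. The symbol $o_\beta(1)$ refers to $\beta\to\infty$, whereas $O(L^2)$ and $o(L^3)$ refer to $L\to\infty$ with everything else fixed. The side $L$ is an even integer. Balls and $|x|$ are Euclidean, and distances to sets are taken in the maximum norm.

A \emph{region} $R$ is a finite union of unit cubes $k+[0,1)^3$, $k\in\mathbb Z^3$. It has volume $|R|$ and area $|\partial R|$. The \emph{depth} of a point is its distance to $R^c$. Each unit cube contains at most one center.

\subsection{Surface charges and local energies}

We adapt Onsager's smearing of the charges \cite{Onsager} to cubes. Let $\nu$ be the harmonic measure of the surface of a unit cube, seen from its center. On each face its density is
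\begin{equation}
f(y)=2\sum_{j,k\ge1\ {\rm odd}}\frac{\cos(j\pi y_1)\cos(k\pi y_2)}{\cosh\big(\frac\pi2\sqrt{j^2+k^2}\big)},\qquad |y|_\infty\le\tfrac12 .
\end{equation}
This function is analytic, positive inside the face and zero on its edges. We extend it by zero.

Put $M=\int|y|^{-1}\nu(dy)$ and $F=2\pi\int f^2$. By the method of images, $M$ is the Madelung constant of rock salt. For a cube of side $\sigma$ it becomes $M/\sigma$. Hadamard's variation formula gives the derivative at $\sigma=1$ as $-4\pi\cdot6\cdot\frac12\int f^2$, whence $F=M/6$.

Let $\nu_i$ be $\nu$ centered at $x_i$, and $\varrho=\sum q_i\nu_i$. Outside its cube, $\nu_i$ has the potential of a point charge. For disjoint cores we therefore have exactly
\begin{equation}\label{W}
H=W-\tfrac12MN,\qquad W=\sup_\psi\big[\langle\varrho,\psi\rangle-D(\psi)\big]\ge0,\qquad D(\psi)=\frac1{8\pi}\int|\nabla\psi|^2 .
\end{equation}
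Here $\psi$ is continuous and vanishes at infinity, and $W$ is the field energy of $\varrho$. In a perfect rock salt crystal the charges of touching faces cancel.

We replace $\mu$ by the variable $m$ defined by
\begin{equation}\label{z}
z=e^{\beta(\mu+M/2)}=(\beta F)^3e^m ,
\end{equation}
and assume $|m|\le1$ and $\beta$ large. The symbol $\int_RdX$ stands for the sum over charges and the integral over allowed positions in $R$, with the factor $z^N/N!$. Thus $\Xi_\Lambda=\int_\Lambda dX\,e^{-\beta W}$. The measure $dX$ is the restriction to allowed configurations of a product over unit cubes, each factor having mass $1+2z$.

The mean charge density vanishes by symmetry. Jensen's inequality then makes $\ln\Xi$ superadditive over boxes at distance at least $1$ \cite{Griffiths}. It is also increasing in $\Lambda$ and at most $L^3\ln(1+2z)$. Hence $P(m)=\beta p$ exists. It is convex, with slope $\rho\in[0,1]$.

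Let $W_R$ be the supremum in (\ref{W}) over functions which vanish except at depth $>1$ in $R$. It depends only on the ions in $R$, and
\begin{equation}\label{super}
W\ge\sum_jW_{R_j}\qquad\mbox{for disjoint regions }R_j .
\end{equation}
By duality, $W_R$ is the minimum of $(8\pi)^{-1}\int_R|E|^2$ over fields with ${\rm div}\,E=4\pi\varrho$ at depth $>1$.

Consider the face of ion $i$ with outward normal $e$. Its \emph{mismatch} $u$ is the smaller of $1$ and $\min_j|x_j-x_i-e|$, where $j$ runs over the ions of opposite charge. If $u\le1/10$, the minimizing ion is unique and is called the partner. This relation is symmetric, and the two faces form a \emph{bond}. The vector $x_j-x_i-e$ then has a normal component $g\ge0$ (the gap) and a tangential component of length $s$ (the slip). We write $Q_R=\sum u^2$, summed over the faces of the ions of depth $\ge5$ in $R$.

\begin{lemma}\label{lower}
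There is $c_1>0$ such that, for all small $\delta$,
\begin{equation}
W_R\ge(1-C\delta)F\sum g+2c_1Q_R .
\end{equation}
The sum runs over the bonds with $u\le\delta^2$ between ions of depth $\ge5$.
\end{lemma}

\begin{proof}
We first show that, if ${\rm div}\,E=4\pi\varrho$ in the ball $B_i$ of radius $2$ about $x_i$, each face of $i$ obeys
\begin{equation}\label{L1}
u\le C\int_{B_i}|E| .
\end{equation}
Otherwise there are configurations with $x_i=0$ and $u_n>n\int|E_n|$. Along a subsequence they converge locally to an allowed configuration with $\varrho=0$ in $B_i$. The interior of the face is connected, and its charge density does not vanish. That density must be cancelled by faces of cubes on the other side of the plane. These faces are disjoint and their densities vanish on their edges, so a single one coincides with the given face and has the opposite sign. Thus $u_n\to0$.

When $u\le1/10$, only the two bonded faces meet the ball of radius $1/4$ about the center of the face. Let $v$ be a limit of the unit vectors $(x_j-x_i-e)/u_n$. For smooth $\psi$ supported in that ball, $\langle\varrho_n,\psi\rangle/u_n\to0$, which gives $\int f\,v\cdot\nabla\psi=0$. So $v$ is tangential and $v\cdot\nabla f=0$ near the center, hence on the whole face by analyticity. This is impossible, and (\ref{L1}) follows.

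Now let $E$ be the minimizing field, and take a bond with $u\le\delta^2$. Use coordinates $(y,t)$ in which its faces lie at $t=0$ and $t=g$. Its \emph{prism} is the set $|y|_\infty<\frac12-3\delta$, $-\delta<t<g+\delta$. No third cube comes within $\delta$ of the prism, and the prism stays $2\delta$ away from the lateral faces of both ions. Different prisms are therefore disjoint.

Let $f_\delta$ be $f$ cut off linearly between the distances $4\delta$ and $3\delta$ from the edges. Let $\gamma(t)$ be piecewise linear, with values $0,\frac g2,-\frac g2,0$ at $t=-\delta,0,g,g+\delta$. For $\psi=4\pi q_if_\delta\gamma$ and $g,s\le\delta^2$ one finds
\[
\langle\varrho,\psi\rangle=2Fg\,(1+O(\delta)),\qquad D(\psi)=Fg\,(1+O(\delta)).
\]
The field energy in the prism is thus at least $(1-C\delta)Fg$.

Let $\Pi$ be the union of the prisms. Since $|\Pi\cap B_i|\le C\delta$, eq.~(\ref{L1}) and the Schwarz inequality give
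\[
Q_R\le C\int_{R\setminus\Pi}|E|^2+C\delta\int_\Pi|E|^2 .
\]
The remaining fraction $1-\delta$ of the energy in $\Pi$ yields the gap term.
\end{proof}

The constant $F$ is sharp, as the next bound shows.

\begin{lemma}\label{upper}
Let $\varrho_{\cal B}$ be the charge on a set ${\cal B}$ of bonds, and let $D_{\cal B}$ be the integral $D$ restricted to the points within distance $2$ of their faces. For $0<\epsilon<1$,
\begin{equation}\label{EB}
\langle\varrho_{\cal B},\psi\rangle-D_{\cal B}(\psi)\le{\cal E}_\epsilon({\cal B})\equiv\sum_{\cal B}\big[(1+\epsilon)Fg+Cs^2/\epsilon\big].
\end{equation}
\end{lemma}

\begin{proof}
For a bond along the axis $\alpha$, carry the lower face across the gap. The integral of $\psi$ over its charge changes by at most
\[
\int f\,|\partial_\alpha\psi|\le(1+\epsilon)Fg+\frac1{8\pi(1+\epsilon)}\int|\partial_\alpha\psi|^2 ,
\]
the integrals being over the swept volume. These volumes are disjoint for a given $\alpha$, and different axes involve different components of $\nabla\psi$.

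There remains a planar density $f(y)-f(y-y_0)$ with $|y_0|=s$. It has zero mean and $L^2$ norm at most $Cs$. By the trace and Poincar\'e inequalities it contributes at most $Cs\|\nabla\psi\|_2$, the norm being taken on a cube of side $2$ about the face. These cubes have bounded overlap, so the unused fraction $\epsilon/(1+\epsilon)$ of $D_{\cal B}$ absorbs these terms up to $Cs^2/\epsilon$ each.
\end{proof}

\subsection{The screening inequality}

Let $S\subset\Lambda$ be a region containing all the unit cubes which touch $\partial\Lambda$. Let $W^S\le W$ be the supremum in (\ref{W}) restricted by
\begin{equation}\label{class}
|\psi(x)|\le C_0,\qquad|\psi(x)-\psi(y)|\le C_0|x-y|^{1/2}\qquad(x,y\in S\cup\Lambda^c).
\end{equation}
In $W^S$ an uncompensated charge in $S$ costs an amount only linear in that charge. Replacing $W$ by $W^S$ nevertheless changes the partition function very little.

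\begin{lemma}\label{screen}
For a suitable absolute constant $C_0$ and large $\beta$,
\begin{equation}
\int_\Lambda dX\,e^{-\beta W^S}\le\Xi_\Lambda\exp\big(e^{-\beta/2}|S|\big).
\end{equation}
\end{lemma}

\begin{proof}
Divide $\Lambda$ into boxes of side $2$. In each box which meets no core of $X$, place a cube of charge $q_i=0$ at a uniformly random position. Let $V(x)=1+10^{-3}\,{\rm dist}(x,S\cup\Lambda^c)$. Give all cubes, old and new, the charges $q_i'\in\{-1,0,1\}$ which minimize
\[
W(q')+\sum_i\big[V(x_i)+\tfrac12M\big]\,|q_i'-q_i| .
\]
Let $X'$ consist of the charged cubes, let $\phi$ be the potential of $\sum q_i'\nu_i$, and put $\phi_i=\langle\nu_i,\phi\rangle$. Changing $q_i'$ by $\pm1$ changes $W$ by $\pm\phi_i+M/2$. Minimality therefore gives
\begin{align}
&\pm\phi_i>V(x_i)+M\ \Longrightarrow\ q_i'=\mp1,\label{min1}\\
&(q_i-q_i')\,\phi_i\ge V(x_i)\,|q_i-q_i'| .\label{min2}
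\end{align}

We claim that $|\phi|\le V+C$. Suppose that the maximum of $|\phi|-V$ is large and is reached at $x_0$, say with $\phi(x_0)>0$. Outside $\Lambda$ the function $V$ is constant, so by the maximum principle we may take $x_0$ within $1/2$ of $\Lambda$. In the ball of radius $30$ about $x_0$, $\phi$ differs from a harmonic function by at most $C$, and $\phi\le\phi(x_0)+1$. Harnack's inequality gives $\phi\ge\phi(x_0)-C$ in the ball of radius $20$.

By (\ref{min1}), every cube which meets the ball of radius $10$ is then negative. At least one cube lies entirely in the ball of radius $7$, since every box meets a cube. The mean of $\phi$ over the sphere of radius $10$ thus exceeds $\phi(x_0)$ by at least $1/7-1/10$. Maximality allows an excess of only $10^{-2}$, which proves the claim.

The potential of a single cube is H\"older continuous, and a bounded harmonic function is locally Lipschitz. So $\phi$ satisfies (\ref{class}). Taking $\psi=\phi$ and using (\ref{min2}),
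\[
W^S(X)\ge W(X')+\sum_{q_i'\ne q_i}V(x_i).
\]
We now sum over all possible $q'$ and integrate. One recovers $X$ from $X'$ by reversing some charges, removing some ions and adding some ions. These operations carry the weights $1$, $1/z\le1$ and $z$, each multiplied by $e^{-\beta V}$. The total factor is at most
\[
\prod_{x\in X'}\big(1+2e^{-\beta V(x)}\big)\exp\Big(2z\int_\Lambda e^{-\beta V}\Big)\le\exp\big(Cze^{-\beta}|S|\big),
\]
and $z\le C\beta^3$.
\end{proof}

\subsection{The bulk free energy}

We write $m_+=\max(m,0)$.

\begin{lemma}\label{bulk}
Uniformly in $R$ and in $|m|\le1$,
\begin{equation}
\int_RdX\,e^{-\beta W_R+c_1\beta Q_R}\le\exp\big\{(m_++o_\beta(1))|R|+\beta^{1/2}|\partial R|\big\}.
\end{equation}
\end{lemma}

\begin{proof}
Take $n=\lfloor\beta^{1/10}\rfloor$ and apply Lemma~\ref{lower} with $\delta^2=1/(100n)$. Consider the blocks of a grid of mesh $n$ which lie at depth $\ge5$. The rest of $R$ has volume at most $Cn^3|\partial R|$ and gives the surface term. Each block is of one of three types, depths being now measured in the block.

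(a) Some ion of depth $\ge2$ has a face with $u>\delta^2$. The weight is at most $(1+2z)^{n^3}e^{-c_1\beta\delta^4}\le1$.

(b) There is no ion of depth $\ge4$. The weight is at most $(1+2z)^{Cn^2}$.

(c) In the remaining case, start from an ion $x$ of depth $\ge4$ and follow the bonds. Every point of $x+\mathbb Z^3$ of depth $\ge3$ has a unique ion within $3n\delta^2=0.03$. The block thus contains an alternating, fully bonded cubic array of side $n'=n-7$. The other ions number at most $Cn^2$ and contribute $e^{Cn^2\ln\beta}$. On each of the $3n'^2$ lines of the array, the coordinates along the line are fixed by the first one and by the gaps. Integration over the gaps bounds the weight of the array by
\[
2z^{n'^3}\Big\{n\,\big[(1-C\delta)\beta F\big]^{-(n'-1)}\Big\}^{3n'^2}\le\exp\big(m_+n^3+C\delta n^3+Cn^2\ln\beta\big).
\]
We add the three bounds and multiply over the blocks.
\end{proof}

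For the opposite bound we need trial crystals with the full entropy of three families of hard rods. The close packing limit of neutral cubes goes back to Hoover \cite{Hoover}. No novelty is claimed for the following statement, which is proved for completeness.

\begin{lemma}\label{brick}
For every $\epsilon>0$ there are an even integer $b$ and a set ${\cal V}$ of families $v_k\in[0,b]^3$, $k\in\{0,\dots,b-1\}^3$, of volume at least $e^{(3-\epsilon)b^3}$, with the following property. Whenever $d=k'-k$ has $|d|_\infty=1$, there is an $\alpha$ with $d_\alpha\ne0$ and $d_\alpha(v_{k'\alpha}-v_{k\alpha})\ge0$.
\end{lemma}

\begin{proof}
Take integers $n\,|\,n_1\,|\,b$. Cut every line parallel to the axis $\alpha$ into segments of $n$ sites. On segment number $j=0,1,\dots$, let the $y_{k\alpha}$ increase along the line and lie in $[jn,(j+1)n]$. These families have volume $(n^n/n!)^{3b^3/n}$.

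Let $\Omega$ be antisymmetric, with $\Omega_{12}=2$ and $\Omega_{23}=\Omega_{31}=1$. Put
\[
v_{k\alpha}=y_{k\alpha}+4n\lfloor k_\alpha/n_1\rfloor+n\sum_\gamma\Omega_{\alpha\gamma}\,(k_\gamma\bmod n_1).
\]
The property is clear if $d$ has one nonzero component. Otherwise note that $d_\alpha(y_{k'\alpha}-y_{k\alpha})\ge-n$, and let $I$ be the set of $\alpha$ for which $\lfloor k_\alpha/n_1\rfloor$ changes.

If $I$ is empty, then $d_\alpha(v_{k'\alpha}-v_{k\alpha})\ge n[d_\alpha(\Omega d)_\alpha-1]$. The integers $d_\alpha(\Omega d)_\alpha$ sum to zero. They do not all vanish, because the off-diagonal entries of $\Omega$ are nonzero and its kernel is spanned by $(1,1,2)$. One of them is therefore at least $1$.

If $I$ is not empty, then for $\alpha\in I$
\[
d_\alpha(v_{k'\alpha}-v_{k\alpha})\ge-n+4n-3n-n(n_1-1)\sum_{\gamma\in I}d_\alpha\Omega_{\alpha\gamma}d_\gamma .
\]
The right sides sum to zero over $I$, so one of them is nonnegative.

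Each component of $v$ ranges over an interval of length at most $b+4nb/n_1+3nn_1$. We translate and contract it into $[0,b]$, which preserves the property, and take $n$, $n_1/n$ and $b/(nn_1)$ large.
\end{proof}

Put $a=1+T/F$. A \emph{brick} of stretch $t\in[\frac12,2]$ is a translate of the set of $b^3$ alternating ions at the points
\[
k+(T/F)(v_{k1},v_{k2},tv_{k3}),\qquad v\in{\cal V}.
\]
For small $T$ its cores are disjoint and fit in a box of sides $ab$, $ab$ and $(1+tT/F)b$. By (\ref{z}) its measure is at least $\exp\{(m+3+\ln t-\epsilon)b^3\}$. When such boxes are stacked, the gaps add up to at most $(2+t)T/F$ per ion. Including the gap term of $e^{-\beta{\cal E}_\epsilon}$, the weight per ion is thus at least
\begin{equation}\label{perion}
\exp(m+1+\ln t-t-5\epsilon).
\end{equation}

Fill $\Lambda$ with bricks of stretch $1$, and let $S$ be a boundary layer of thickness $4b$. The slips are at most $CbT$, so $\beta s^2\to0$. By (\ref{class}) the unbonded outer faces add $O(L^2)$ to $W^S$. Lemmas~\ref{upper} and~\ref{screen} give $P\ge m-5\epsilon-o_\beta(1)$ for every $\epsilon$. Also $P\ge0$. Together with Lemma~\ref{bulk} and Jensen's inequality this yields
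\begin{equation}\label{P}
P(m)=m_++o_\beta(1),\qquad\limsup_{L\to\infty}L^{-3}\langle Q_\Lambda\rangle\le T\,o_\beta(1),
\end{equation}
uniformly in $|m|\le1$. The density therefore rises steeply near $m=0$. It remains to show that the rise is a true discontinuity at fixed $T$.

\subsection{The matching procedure}

Fix a small $\eta>0$. Constants which depend on $\eta$ are written $C_\eta$. We put $\epsilon=\eta^2$, take $b$ from Lemma~\ref{brick}, and define
\begin{equation}\label{scales}
h=\lceil\eta^{-1}\rceil,\quad r=\lceil\eta^{-3}\rceil,\quad\lambda=\lceil b\eta^{-3}\beta^{1/2}\rceil,\quad w\sim\beta/\eta,\quad\ell\sim K\beta .
\end{equation}
Here $w$ and $\ell$ are even multiples of $\lambda$. The constant $K$ is large depending on $\eta$, and $\beta$ is large depending on $\eta$ and $K$.

Let $A$ be a union of cells of an integer grid of mesh $\ell$, at distance at least $2\ell$ from $\Lambda^c$. Let $A'$ be the part of $\Lambda$ at distance at least $w$ from $A$. The central square of side $\ell-8w$ of each cell face in $\partial A$ is divided into \emph{patches} of side $\lambda$. Their translates across the corridor are the patches of $A'$.

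We describe everything for a horizontal patch with its region below it. The patch is \emph{coherent} if there are a sign $q$ and a point $\theta$ with the following properties. The point $\theta$ belongs to a fixed grid of mesh $\eta^2/10$ and lies under the patch, at a depth between $3$ and $4$. All but $\eta\lambda^2$ of the points $\theta+(k_1,k_2,0)$ under the patch have an ion of charge $q(-1)^{k_1+k_2}$ within $\eta^2$. These ions are called \emph{matched}.

The label $\omega=0$ will denote the vapor and $\omega=1$ the dense phase. The boundary defect $\Delta^\omega$ is the sum of two terms:
\begin{itemize}
\item $\sum u^{1/2}$ over the faces of the ions under a patch, at a depth in $[2,h+11]$;
\item for $\omega=0$, the number of ions under a patch at depth $<2$, and for $\omega=1$, $\lambda^2$ times the number of incoherent patches.
\end{itemize}
For $R=A$ or $A'$, and a large absolute constant $C_2$, let
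\begin{equation}
Z^\omega(R)=\int_RdX\,e^{-\beta W_R-C_2\beta\Delta^\omega}.
\end{equation}

\begin{lemma}\label{match}
For $|m|\le\eta^2$ and $\omega=0,1$,
\begin{equation}
Z^\omega(A)\,Z^\omega(A')\le\Xi_\Lambda\exp\big\{C\eta\beta|\partial A|+O(L^2)\big\}.
\end{equation}
\end{lemma}

\begin{proof}
Given $X$ in $A$ and $Y$ in $A'$, we build a configuration in $\Lambda$. For $\omega=0$ it is $X\cup Y$. For $\omega=1$ we erase some ions and insert a set $U$ of new ones, as follows. Let the cell face lie in the plane $x_3=0$.

\textit{Erasure.} Fix $(\theta,q)$ for each patch. For an incoherent patch the choice is arbitrary and no ion is matched. Under the patch, erase all unmatched ions above the height $\theta_3-\frac12$.

\textit{Towers.} On each patch we build a tower of square alternating sheets, with spacing $a$ in all three directions. The first sheet consists of the sites $\theta+(ak_1,ak_2,1+2\eta^2)$ at distance $\ge2\eta\lambda$ from the rim, with charges $-q(-1)^{k_1+k_2}$. The top of the tower, defined to be $a/2$ above the last sheet, has a height in $[r-1,r+1]$.

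Successive sheets are shifted horizontally by equal steps of size at most $C/r$. The steps are chosen so that the last sheet agrees, in positions and charges, with one alternating lattice of spacing $a$ fixed for the whole cell face. Each ion moves freely in a cube of side $T$ about its site. Since $T<a-1$, no cores overlap.

The same is done from the side of $A'$. There the towers end within $1$ of the height $r+Jab$, where $J$ is the largest integer with $2r+Jab\le w$.

\textit{Wall.} Between the towers we put vertical columns of $J$ bricks, in register with the fixed horizontal lattice. At distance $\ge\eta\lambda$ from the rim of a patch, the bottom of a column is level with the top of the tower. It passes linearly to the height $r$ at the rim. The tops of the columns are fixed in the same way.

The height of a column differs from $Jab$ by at most $2$, so its stretch is $t=1+O(\beta/w)=1+O(\eta)$. The slip between adjacent columns is at most $Cb/(\eta\lambda)$.

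\textit{Weight of $U$.} Let ${\cal B}$ be the set of bonds between lattice neighbors of $U$. In the wall, $\beta s^2/\epsilon\le C\eta^2$ by (\ref{scales}). By (\ref{perion}) each wall ion has weight at least $e^{-C\eta^2}$, because $1+\ln t-t$ is of second order in $t-1$. There are at most $w$ such ions per unit area. The towers cost at most $C(r+b)+C\beta/(r\epsilon)\le C\eta\beta$ per unit area in the exponent. Hence
\begin{equation}\label{U}
\int dU\,e^{-\beta{\cal E}_\epsilon({\cal B})}\ge e^{-C\eta\beta|\partial A|}.
\end{equation}

\textit{Energy.} We now treat both values of $\omega$. Let $S$ be the part of $\Lambda$ within $2w$ of $\partial A\cup\partial\Lambda$, and let $\psi$ obey (\ref{class}). Put $\chi_A=\cos\xi$, where $\xi=\pi/2$ up to depth $10$ in $A$, and $\xi$ decreases linearly to $0$ at depth $10+h$. The Schwarz inequality gives the usual localization bound
\[
|\nabla(\chi_A\psi)|^2\le|\nabla\psi|^2+\psi^2|\nabla\xi|^2 .
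\]
Nothing has been changed on the support of $\chi_A$. So $\langle\varrho,\chi_A\psi\rangle$ is at most $W_A(X)+C|\partial A|/h$ plus the part of $D(\psi)$ on that support. The same holds for $A'$, with an additional $O(L^2)$.

The remainder $\tilde\psi=(1-\chi_A-\chi_{A'})\psi$ is bounded and H\"older continuous with absolute constants. For the bonds of ${\cal B}$ we use Lemma~\ref{upper}, whose domain of integration misses both supports. Any other bond contributes at most $Cu^{1/2}$ to $\langle\varrho,\tilde\psi\rangle$, and any single face at most $C$. Old ions of depth $>h+11$ do not contribute. The remaining faces are counted as follows.
\begin{itemize}
\item Old ions not under a patch, and the sides of the walls, give $Chw\ell\le\eta\ell^2$ per cell face, plus $O(L^2)$.
\item Old ions under a patch at depth $\ge2$ give at most $C\Delta^\omega$, apart from the faces whose partner was erased. For $\omega=0$ the ions at depth $<2$ are counted in $\Delta^0$.
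\item For an incoherent patch, the faces whose partner was erased and the bottom of the tower give $C\lambda^2$, which is counted in $\Delta^1$.
\item For a coherent patch, the top faces of the matched ions and the bottom faces of the tower form bonds with $u\le4\eta^2$, up to $C\eta\lambda^2$ exceptions. Their total is $C\eta\lambda^2$.
\item For a coherent patch, any other lost partner was an unmatched ion within $0.6$ of the height $\theta_3$. Its core filled a volume $\ge0.4$ of the slab $|x_3-\theta_3|<\frac12$. The matched ions leave only $C\eta\lambda^2$ of this slab free, so these faces give $C\eta\lambda^2$. This bound includes the $O(\lambda)$ faces at the rim.
\item The sides of a tower and the uncovered ends of the wall columns give $C\eta\lambda^2$ per patch.
\end{itemize}
For the new configuration we have obtained
\[
W^S\le W_A(X)+W_{A'}(Y)+C_2\big[\Delta^\omega(X)+\Delta^\omega(Y)\big]+{\cal E}_\epsilon({\cal B})+C\eta|\partial A|+O(L^2).
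\]

\textit{Summation.} Once all pairs $(\theta,q)$ are fixed, the range of $U$ does not depend on $X$ and $Y$, and the new configuration determines $U$ and the retained ions. Integration over the erased ions gives at most $(1+2z)^{C|\partial A|}$. The choices of $(\theta,q)$ number at most $e^{|\partial A|}$. Both factors, and the one in Lemma~\ref{screen}, are below $e^{\eta\beta|\partial A|+O(L^2)}$. Eq.~(\ref{U}) and Lemma~\ref{screen} complete the proof.
\end{proof}

\subsection{Technical details}

We must check that $\Delta^\omega$ is small on average. A \emph{minority cube} is an occupied unit cube if $\omega=0$, and an empty one if $\omega=1$. For a given patch, let ${\cal N}$ be the number of minority cubes in the four layers under it. Let $\widehat Q=\sum u^2$ over the ions at a depth in $[2,h+11]$ and within horizontal distance $3\lambda$ of the patch.

\begin{lemma}\label{patch}
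The patch contributes at most $C\eta\lambda^2+2{\cal N}+C_\eta\lambda^2\widehat Q$ to $\Delta^\omega$.
\end{lemma}

\begin{proof}
The first term of $\Delta^\omega$ is bounded by means of $u^{1/2}\le\eta/h+(h/\eta)^3u^2$. For $\omega=0$ the second term is at most ${\cal N}$. For $\omega=1$ it suffices to prove coherence when ${\cal N}<\lambda^2/2$ and $\widehat Q$ is below a constant depending on $\eta$.

Consider the ions at a depth in $[2.5,4.5]$ and within horizontal distance $\lambda+1$ of the patch. From such an ion, walk $\lambda$ steps from partner to partner in each of the four horizontal directions. Call the ion \emph{crooked} if the accumulated mismatch exceeds $\eta^2/3$ on one of these walks. Until that happens the walk is well defined and reversible, so a given face is reached from at most $\lambda$ starting ions. The number of crooked ions is thus at most
\[
3\lambda\eta^{-2}\sum u\le C_\eta\lambda^2\widehat Q^{1/2}.
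\]

An ion which is not crooked is the middle of a row of $2\lambda+1$ ions along the first axis. Each crooked ion lies in at most $2\lambda+1$ such rows. Hence at most $C_\eta\lambda^2\widehat Q^{1/2}$ rows contain more than $\eta\lambda$ crooked ions.

The fourth layer under the patch contains more than $\lambda^2/2$ ions. For small $\widehat Q$, one of them is not crooked and has at most $\eta\lambda$ crooked ions in its row. Walking along the second axis from the other ions of that row gives the required sheet, with $\theta$ a grid point next to the chosen ion.
\end{proof}

The next bound is the essential input of the contour argument. It holds for regions of any size and shape, and its surface term is small compared with $\beta$.

\begin{lemma}\label{surface}
Suppose that $|m|\le\eta^2$, that $P'(m)$ exists and that $|P'(m)-\omega|\le3\eta$. Then, uniformly in $A$,
\begin{equation}\label{surf}
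\ln Z^\omega(A)\le P(m)|A|+C\eta\beta|\partial A|+o(L^3).
\end{equation}
The same holds at any limit of such values of $m$.
\end{lemma}

\begin{proof}
We bound $Z^\omega(A')$ from below by the Gibbs variational principle. Repeat $\Lambda$ with period $L+1$, put independent equilibrium configurations in the copies, and translate the array by an integer vector. The restriction to $A'$ is the trial state. We average the resulting inequality over the $(L+1)^3$ translations.

Let $\Sigma=\ln\Xi_\Lambda+\beta\langle W\rangle$ be the entropy of one copy relative to $dX$. Order its unit cubes, and write $\Sigma$ as the sum of the conditional entropies of each cube given the earlier ones. The entropy of any set of cubes is at least the sum of their terms, since conditioning lowers entropy. The averaged entropy in $A'$ is therefore at least $|A'|\Sigma/(L+1)^3$.

We bound $W_{A'}$ by the field of the copies which meet $\Lambda$. Their fields are independent and have zero mean. The averaged energy is therefore at most $|A'|\langle W\rangle/(L+1)^3$.

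By convexity $\langle N\rangle/L^3\to P'(m)$, so for large $L$ the mean fraction of minority cubes is at most $4\eta$. By (\ref{P}) the mean of $\widehat Q$ is at most $C_\eta\lambda^2T\,o_\beta(1)=o_\beta(1)$. Lemma~\ref{patch} then bounds the mean of $\Delta^\omega$ by $C\eta|\partial A|$. Thus
\[
\ln Z^\omega(A')\ge P|A'|-C\eta\beta|\partial A|-o(L^3).
\]
Now $|A'|\ge L^3-|A|-Cw|\partial A|$ and $0\le Pw\le C\eta\beta$, so Lemma~\ref{match} gives (\ref{surf}). The last assertion holds because $\ln Z^\omega(A)$ has slope at most $L^3$ in $m$.
\end{proof}

Finally we show that an interface has a much larger cost.

\begin{lemma}\label{cell}
There is $c_3>0$ with the following property. Let $\kappa=c_3\eta^{2/3}$, and let $R$ be a cube of side $3\ell$ with $Q_R\le\kappa\ell^2$. Then, for one value of $\omega$, $R$ contains at most $\eta\ell^3$ minority cubes.
\end{lemma}

\begin{proof}
Let $R'$ be the part of $R$ at depth $\ge20$, and ${\cal O}$ the union of the open balls of radius $3$ about the ions. A point of $\partial{\cal O}$ is at distance $3$ from some $x_i$, and so within $2.6$ of one of the six points $x_i+e$. The corresponding face has $u\ge0.4$. The area of $\partial{\cal O}\cap R'$ is thus at most $C\kappa\ell^2$. By the isoperimetric inequality in a cube, either $R'\cap{\cal O}$ or $R'\setminus{\cal O}$ has volume at most $C\kappa^{3/2}\ell^3$.

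The cores lie in ${\cal O}$. By following bonds from $x_i$ one sees that they cover the ball about $x_i$ up to a volume $C\sum u$, summed over the ions within distance $10$. (This is trivial if that sum exceeds $1/10$.) They therefore cover $R'\cap{\cal O}$ up to a volume $C(\ell^3Q_R)^{1/2}$. So the number of ions in $R$ is within $C\kappa^{3/2}\ell^3+C\ell^{5/2}$ of $0$ or of $|R|$.
\end{proof}

\section{Results}

\subsection{The density jump}\label{jump}

By (\ref{P}) and convexity there are $m_0\le m_1$, both $o_\beta(1)$, at which $P$ has supporting lines of slopes $3\eta$ and $1-3\eta$. We prove that $m_0=m_1$ for small $\eta$ and large $\beta$. Suppose on the contrary that $d=(m_1-m_0)/2>0$. All averages below are taken at $m_*=m_0+d$. Convexity gives
\begin{equation}\label{convex}
P(m_0)\le P(m_*)-3\eta d,\qquad P(m_1)-d\le P(m_*)-3\eta d .
\end{equation}

\textit{Contours.} Let $L$ be a multiple of $\ell$, and divide space into cells of side $\ell$. Two cells are adjacent if they touch, and distances between cells are counted in cells. A cell is \emph{good} if the concentric cube $R$ of side $3\ell$ lies in $\Lambda$ and has $Q_R\le\kappa\ell^2$. All other cells are \emph{bad}. Lemma~\ref{cell} gives each good cell a label $\omega$, and adjacent good cells have the same label.

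The \emph{contours} are the connected components of the set of cells within distance $3$ of a bad cell. Given an integer $k\ge1$, a contour is \emph{large} if its diameter is at least $k$, and \emph{small} otherwise. Let $G_k$ be the set of cells of $\Lambda$ in large contours, and $|G_k|$ their number.

The \emph{hull} of a small contour is the contour together with the bounded components of its complement. It meets no large contour. The cells outside a hull and adjacent to it form a connected set (ref.~\cite{FV}, Sec.~7.2 and Appendix~B.15), so they have a single label. Give this label to all cells of each maximal hull.

The set $\Lambda\setminus G_k$ now splits into two sets $A_0$ and $A_1$ which are not adjacent to each other. A cell of $A_\omega$ adjacent to $G_k$ is surrounded up to distance $3$ by good cells of original label $\omega$. Let ${\cal N}_k$ be the number of occupied unit cubes in $A_0$ plus the number of empty ones in $A_1$.

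\textit{The weight of large contours.} We claim that, with $\tau=c\kappa\beta\ell^2$ and uniformly in $G$,
\begin{equation}\label{Peierls}
\big\langle e^{-d{\cal N}_k}\,{\bf 1}(G_k=G)\big\rangle\le\exp\big\{-\tau|G|-3\eta dL^3+o(L^3)\big\}.
\end{equation}

Translate $A_0$ and $A_1$ by $(j,j,j)$, with $0\le j<\ell$, and apply Lemma~\ref{patch} to the patches of one cell face. As $j$ varies, a unit cube is counted in ${\cal N}$ at most four times, and an ion is counted in $\widehat Q$ at most $Ch$ times. All the cells involved are good. The average contribution of the face to $\Delta^\omega$ is thus at most $C\eta\ell^2+C_\eta\lambda^2\ell$, which is $C\eta\ell^2$ for large $K$. For some $j$ we therefore have
\[
\Delta^0+\Delta^1\le C\eta\ell^2|G| .
\]

Next choose at least $c|G|-O(L^2)$ bad cells in $G$ whose concentric cubes of side $3\ell$ are disjoint and lie in $\Lambda$. These cubes miss the translated sets $A_\omega$. There are at most $\ell C^{|G|}$ choices of $j$, of the labels and of these cells.

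For each choice, apply (\ref{super}) to the translated $A_0$ and $A_1$, to the chosen cubes, and to the rest of $\Lambda$. Drop the hard core between different regions, so that the integral factorizes.
\begin{itemize}
\item Each chosen cube has $Q_R>\kappa\ell^2$. By Lemma~\ref{bulk} it gives at most $\exp\{-(c_1\kappa-o_\beta(1))\beta\ell^2\}$, since $m_*=o_\beta(1)$ and $\ell\sim K\beta$.
\item The rest has volume at most $\ell^3|G|$ and area at most $C\ell^2|G|$. By the same lemma it gives at most $\exp\{o_\beta(1)\beta\ell^2|G|\}$.
\item The translation changes $d{\cal N}_k$ by at most $Cd\ell^3|G|=o_\beta(1)\beta\ell^2|G|$.
\item In $A_0$, the factor $e^{-d{\cal N}_k}$ turns $m_*$ into $m_0$. In $A_1$, it turns $m_*$ into $m_1$ and leaves a factor $e^{-d|A_1|}$.
\end{itemize}
By Lemma~\ref{surface} and (\ref{convex}), the regions $A_0$ and $A_1$ together give at most
\[
\exp\big\{[P(m_*)-3\eta d]\,(L^3-\ell^3|G|)+C\eta\beta\ell^2|G|+o(L^3)\big\}.
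\]
We divide by $\Xi_\Lambda$ and use $P\ge0$. Since $\kappa=c_3\eta^{2/3}$ is much larger than $C\eta$ for small $\eta$, eq.~(\ref{Peierls}) follows.

\textit{The contradiction.} Each component of $G$ has at least $k$ cells, and at most $C^n$ connected sets of $n$ cells contain a given cell. With $n_c=(L/\ell)^3$ the number of cells,
\[
\sum_Ge^{-\tau|G|/2}\le\exp\big(n_ce^{-\tau k/4}\big).
\]
Multiply (\ref{Peierls}) by $e^{\tau|G|/2}$, sum over $G$ and apply Jensen's inequality. Choose a sequence of $L$ along which all the limits $g_k=\lim\langle|G_k|\rangle/n_c$ and $\bar n_k=\lim\langle{\cal N}_k\rangle/L^3$ exist. With $\zeta=d\ell^3$ we obtain
\begin{equation}\label{star}
\tfrac12\tau g_k+\zeta\,(3\eta-\bar n_k)\le e^{-\tau k/4}\qquad\mbox{for all }k\ge1 .
\end{equation}

This inequality is used twice. First, $\bar n_j\le1$ gives $g_j\le2(\zeta+e^{-\tau j/4})/\tau$. A cell outside the large contours and the hulls has at most $\eta\ell^3$ minority cubes. The hull of a contour of diameter $j$ has at most $(j+1)^2$ times as many cells as the contour. Therefore
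\[
\bar n_k\le\eta+\sum_{j=1}^{k-1}(j+1)^2g_j\le\eta+\frac{2k^3\zeta+C}{\tau}.
\]
Since $0<\zeta/\tau=o_\beta(1)$, there is an integer $k\ge1$ with
\[
k^3\le\frac{\eta\tau}{4\zeta}<(k+1)^3 .
\]
For this $k$ we have $\bar n_k\le2\eta$. A second use of (\ref{star}) now gives
\begin{equation}
\frac{\eta^2\tau}{4(k+1)^3}<\eta\zeta\le e^{-\tau k/4}.
\end{equation}
When $\tau$ is large this is false for every $k\ge1$. Hence $m_0=m_1$.

For every small $\eta$, and all $\beta$ above a threshold depending on $\eta$, the density thus jumps from at most $3\eta$ to at least $1-3\eta$. The jump crosses $\rho=1/2$, so its location does not depend on $\eta$. It occurs at $m=o_\beta(1)$, which is (\ref{mucx}) by (\ref{z}) and $F=M/6$. Theorem~\ref{main} is proved.

\subsection{General discussion}

The estimates also describe the two phases. Besides (\ref{P}), we have $\langle e^{\beta W}\rangle\le(1+2z)^{L^3}$, whence $\langle W\rangle\le CL^3T\ln\beta$. As $T\to0$, uniformly for $|\mu-\mu_{\rm cx}|\le T/2$:
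\begin{itemize}
\item The equation of state is $p=\max(0,\mu-\mu_{\rm cx})+o(T)$. In particular the coexistence pressure is $o(T)$.
\item The energy density is $-M\rho/2+O(T\ln\beta)$. The energy of condensation per ion tends to $M/2=0.8738\ldots$
\item The mean of $\sum u^2$ per unit volume is $o(T)$. In the dense phase all but a fraction $o(T)$ of the ions have six partners, in the rock salt arrangement.
\end{itemize}
The last item is a statement about local order. Long range order is neither used nor proved.

\section{Conclusion}

Hard cores and bare Coulomb forces are sufficient to produce a first order transition in continuous three-dimensional space. For the RPM with cubic ions the coexistence line exists at all low temperatures, and it is located by (\ref{mucx}). The threshold $T_0$ is not explicit, because a compactness argument enters Lemma~\ref{lower}.

The cubic shape matters in two ways. It makes the bound $W\ge0$ sharp, whereas the ground state of charged spheres is only presumed to be the CsCl crystal \cite{ZFL}. It also fixes the orientation of the crystal, so that the matching procedure has only translations to absorb. Both points would have to be settled in order to treat spheres by this method. The end of the coexistence line, and with it the universality class studied in refs.~\cite{Caillol,CLW,LFP,KF}, remains without a proof.

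\end{document}
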